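\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Solitary capillary-gravity waves on deep water]{Compactness and global continuation of solitary capillary-gravity waves on deep water}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider irrotational solitary waves on infinitely deep water, under gravity and surface tension, with speed below the minimal phase speed. Such waves have been constructed at small amplitude. We prove that the two families of small symmetric wave packets continue to global, locally analytic curves. Each curve reaches a smooth wave whose surface touches itself and traps a bubble, unless the energy becomes unbounded or the speed approaches the minimal phase speed again. The main step is a compactness theorem for waves of bounded energy, which requires no symmetry, monotonicity or smallness. It shows that, in contrast to finite depth, there are no multi-pulse waves with arbitrarily distant pulses. We also bound the amplitude from above and the speed from below by absolute constants. Singularities are excluded by the univalence of the conformal map. Splitting is excluded because the dipole force between two solitary waves has a fixed sign.
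\end{abstract}

\maketitle

\section{Introduction}

We study two-dimensional solitary waves on an ideal fluid of infinite depth in irrotational motion. Units are chosen so that the density, the gravity and the surface tension equal one. In a frame moving with the wave speed $c$, the free surface is a streamline on which
\begin{equation}\label{eq:bernoulli}
\tfrac12 q^2+y-\kappa=\tfrac12c^2 .
\end{equation}
Here $q$ is the speed of the fluid, $y$ the elevation and $\kappa$ the curvature. Let $z$ map the lower half-plane $\C_-$ conformally onto the fluid, so that the complex potential is $-c\zeta$, and use the Levi-Civita variables $z'=e^{-\tau+i\theta}$. Then $q=ce^{\tau}$ and $\kappa=e^\tau\theta'$. With $\lambda=c^2$, the problem becomes the following system on the real line:
\begin{equation}\label{eq:main}
\Lambda\tau=\lambda\sinh\tau+ye^{-\tau},\qquad
\Lambda y=e^{-\tau}\cos\theta-1,\qquad \theta=H\tau .
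\end{equation}
The operators $H$ and $\Lambda=H\partial_\xi$ are the Fourier multipliers with symbols $-i\operatorname{sgn}k$ and $|k|$. The surface is allowed to overhang. Linear waves satisfy $\lambda=|k|+1/|k|$, so the minimal phase speed corresponds to $\lambda=2$.

Longuet-Higgins \cite{LH} computed a family of solitary waves with $\lambda<2$, which ends in an overhanging wave enclosing a bubble of air. Further branches were computed in \cite{VD,DMV}. The first existence proof is due to Iooss and Kirrmann \cite{IK}, who obtained two families of small wave packets for $\lambda$ close to $2$. Variational constructions of small waves were given by Buffoni \cite{B} and by Groves and Wahl\'en \cite{GW}. The algebraic decay of the waves is studied in \cite{S,W}, and no solitary waves exist if gravity or surface tension is absent \cite{IT}. To our knowledge, it has been open whether the small waves continue to a global family; see \cite{survey} for a survey of the field.

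Global continuation is known for periodic capillary-gravity waves \cite{WW} and for solitary gravity waves in finite depth \cite{AT,CWW}. For solitary waves one has to prevent a wave from splitting into parts that move apart along the curve. In \cite{AT,CWW} this rests on the monotonicity of the profile, and in \cite{CWW} also on the conservation of flow force. Wave packets are not monotone. Moreover, compactness does fail for capillary-gravity waves in finite depth, where multi-pulse waves with arbitrarily distant pulses exist at fixed values of the parameters \cite{BGT,BG}. Two recent papers continue solitary capillary-gravity waves carrying localized vorticity. Du and Zou \cite{DZ} work in infinite depth. Xu, Zhang and Zhang \cite{XZZ} work in finite depth and, under a condition on the capillary length, exclude splitting by evaluating the flow force between the separating parts.

We prove that in infinite depth neither splitting nor the formation of a singularity can occur at bounded energy, and we deduce the global continuation. Seen from afar, a solitary wave is a dipole whose moment is proportional to its kinetic energy \cite{LH,W}. All the moments therefore have the same sign. The force between two groups of waves at distance $R$ is then of exact order $R^{-3}$, and nothing can balance it. To exclude singularities, we regard the first equation of \eqref{eq:main} as a nonlocal Liouville equation and combine Koebe's distortion theorem with an argument of Brezis and Merle \cite{BM} (see \cite{DMR} for the corresponding nonlocal blow-up analysis).

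Section \ref{sec:results} contains the statements. Decay estimates and integral identities are derived in Section \ref{sec:decay}, and a priori bounds in Section \ref{sec:apriori}. The compactness theorem is proved in Section \ref{sec:cc}, following the concentration-compactness scheme of Lions \cite{Lions}. In Section \ref{sec:small} we construct the small waves together with their nondegeneracy, and in Section \ref{sec:global} we continue them.

We write $H^m=H^m(\R)$, $\|\cdot\|_p$ for the norm of $L^p(\R)$, and $\langle\xi\rangle=(1+\xi^2)^{1/2}$. The Poisson kernel is $P_R(\xi)=\pi^{-1}R/(\xi^2+R^2)$. The Hardy class consists of the functions in $L^2$ with spectrum in $k\le0$, that is, with $\im f=-H\re f$. We identify them with their holomorphic extensions $f(\xi-iR)=P_R*f(\xi)$. Constants $C$ may change from line to line.

\section{Assumptions and main results}\label{sec:results}

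By a \emph{solution} we mean a pair $(w,\lambda)$ satisfying the following condition.
\begin{itemize}
\item[(A)] $0<\lambda<2$, and $w=(\tau,y)\in H^1\times H^1$ is a non-zero real solution of \eqref{eq:main}.
\end{itemize}
By \eqref{eq:main}, $w$ then belongs to every $H^m$. Put
\begin{equation}\label{eq:z}
F=-\tau+i\theta,\qquad z(\zeta)=\zeta+\frac1\pi\int_\R\frac{y(t)}{\zeta-t}\dd t\quad(\zeta\in\C_-).
\end{equation}
On the real line $z=\xi+Hy+iy$. The functions $z'-1$ and $e^F-1$ are in the Hardy class and have the same real part. Hence $z'=e^F$, and in particular $y'=e^{-\tau}\sin\theta$. We extend $\tau=-\re F$ to $\C_-$. A solution is a \emph{solitary wave} if in addition
\begin{itemize}
\item[(B)] $z$ is injective on $\R$.
\end{itemize}
By the argument principle, $z$ is then a diffeomorphism of $\overline{\C_-}$ onto the closure of the domain $\Omega$ below the curve $z(\R)$, and it defines a flow in $\Omega$ satisfying \eqref{eq:bernoulli}. A solution for which $z$ is injective in $\C_-$ but not on $\R$ is called a \emph{limiting wave}. A wave is \emph{symmetric} if $w$ is even.

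The energy is the sum of the kinetic, surface and potential energies,
\[
\E=\frac\lambda2\int_\R y\Lambda y\dd\xi+L+V,\qquad
L=\int_\R e^{-\tau}(1-\cos\theta)\dd\xi,\qquad
V=\frac12\int_\R y^2e^{-\tau}\cos\theta\dd\xi .
\]
For a solitary wave all three terms are non-negative. Indeed, by Green's formula, $V$ is the integral of $|\im z|$ over the symmetric difference of $\Omega$ and $\C_-$.

\begin{theorem}[Bounds and compactness]\label{thm:compact}\leavevmode
\begin{itemize}
\item[(i)] There are absolute constants $\lambda_0,C_0>0$ such that every solitary wave satisfies $\lambda\ge\lambda_0$ and $-C_0\le y<\lambda/2$.
\item[(ii)] Let $E>0$ and $\lambda_*<2$. There is a constant $C$ such that every solitary wave with $\E\le E$ and $\lambda\le\lambda_*$ satisfies, after a translation,
\begin{equation}\label{eq:uniform}
\|w\|_{H^2}\le C,\qquad |\tau(\xi)|+|\theta(\xi)|+|y(\xi)|\le C\langle\xi\rangle^{-2}.
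\end{equation}
Every sequence of such waves has a subsequence that, after translations, converges in $H^1$ to a solitary wave or to a limiting wave. For symmetric waves no translation is needed.
\end{itemize}
\end{theorem}

The part of the proof that excludes splitting does not use (B), and it gives the following result.

\begin{corollary}[No distant multi-pulse waves]\label{cor:multi}
Let $m\ge2$ and let $w^1,\dots,w^m\in H^1\times H^1$ be non-zero. There is no sequence of solutions $(w_n,\lambda_n)$ with $\lambda_n\to\lambda\in(0,2)$ and
\[
\Big\|w_n-\sum_{j=1}^m w^j(\cdot-a_n^j)\Big\|_{H^1}\to0,\qquad |a_n^i-a_n^j|\to\infty\quad(i\ne j).
\]
\end{corollary}

\begin{theorem}[Global continuation]\label{thm:global}
For each choice of sign there is a path $(w(s),\lambda(s))$, $0<s<\infty$, of even solutions, continuous in $H^1$ and admitting a real-analytic reparametrization near each point. It begins with symmetric solitary waves for which $\lambda=2-\eps^2$, $\eps\to0$ as $s\to0$, and
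\begin{equation}\label{eq:packet}
y(\xi)=\pm\frac{4\eps}{\sqrt{11}}\sech(\eps\xi)\cos\xi+O(\eps^2)
\end{equation}
uniformly in $\xi$. It does not return to these waves for large $s$. Exactly one of the following holds.
\begin{itemize}
\item[(i)] There is $s_*<\infty$ such that $w(s)$ is a solitary wave for $s<s_*$ and $w(s_*)$ is a limiting wave.
\item[(ii)] Every $w(s)$ is a solitary wave, and
\[
\E(s)+\frac1{2-\lambda(s)}\to\infty\quad\text{as }s\to\infty .
\]
\end{itemize}
\end{theorem}

\begin{remark}
A limiting wave is smooth and traps a bubble. To see this, choose $\xi_1<\xi_2$ with $z(\xi_1)=z(\xi_2)$ and $\xi_2-\xi_1$ minimal. Then $z([\xi_1,\xi_2])$ is a Jordan curve. The fluid domain $z(\C_-)$ is connected and unbounded, and it does not meet $z(\R)$, so it lies outside this curve. We must have $\cos\theta<0$ somewhere on the curve. Thus in case (i) the waves overhang for $s$ close to $s_*$.
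\end{remark}

\begin{remark}
We do not determine which alternative occurs. The computations in \cite{LH,VD} indicate (i) for the waves of depression, which have the lower sign in \eqref{eq:packet}. The theorem excludes the other ways in which the curve could end: a corner, a cusp or a stagnation point, the pinching off of a drop, vanishing speed, a closed loop, and loss of compactness by splitting.
\end{remark}

The continuation uses the following version of the analytic global bifurcation theory of Dancer, Buffoni and Toland \cite{BT}.

\begin{lemma}[{\cite[Theorem 6.1]{CWW}}]\label{lem:CWW}
Let $\mathcal X,\mathcal Y$ be Banach spaces, let $\mathcal U\subset\mathcal X$ be open with $0\in\partial\mathcal U$, and let $\mathcal I=(0,T)$. Let $\mathcal F:\mathcal U\times\mathcal I\to\mathcal Y$ be real-analytic, with $\mathcal F_x$ Fredholm of index $0$ at every zero of $\mathcal F$. Suppose that $(\tilde x(t),t)$, $0<t<t_0$, is a continuous curve of zeros along which $\mathcal F_x$ is invertible, and that $\tilde x(t)\to0$ as $t\to0$. Then this curve extends to a continuous path $(x(s),t(s))$, $0<s<\infty$, of zeros. The path has a real-analytic reparametrization near each point and lies off the initial curve for large $s$. With
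\[
N(s)=\|x(s)\|+\frac1{\dist(x(s),\partial\mathcal U)}+t(s)+\frac1{\dist(t(s),\partial\mathcal I)},
\]
either $N(s)\to\infty$ as $s\to\infty$, or there are $s_n\to\infty$ such that $N(s_n)$ is bounded and $x(s_n)$ has no convergent subsequence.
\end{lemma}

\section{Decay and integral identities}\label{sec:decay}

We write \eqref{eq:main} as
\begin{equation}\label{eq:semilinear}
(\Lambda-\lambda)\tau-y=N_1,\qquad \tau+\Lambda y=\re N_2,
\end{equation}
where
\[
N_1=\lambda(\sinh\tau-\tau)+y(e^{-\tau}-1),\qquad N_2=e^F-1-F .
\]
The symbol of the left-hand side has determinant
\[
p(k)=k^2-\lambda|k|+1\ge(1-\lambda/2)(1+k^2),
\]
so the left-hand side is an isomorphism from $H^1\times H^1$ onto $L^2\times L^2$. Since $N_2$ is in the Hardy class and $F=-(1-iH)\tau$, we obtain
\begin{equation}\label{eq:fixed}
p(\Lambda)F=-(1-iH)\Lambda N_1-N_2,\qquad p(\Lambda)y=-N_1+(\Lambda-\lambda)\re N_2 .
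\end{equation}
Throughout, $u=|F|+|y|$. The first lemma is a convolution argument in the manner of \cite{BL}, arranged so that it is uniform for waves with several pulses.

\begin{lemma}\label{lem:decay}
Let $(w,\lambda)$ be a solution with $\lambda\le\lambda_*<2$ and $\|w\|_{H^1}\le B$. There are $\delta,J,C>0$, depending only on $\lambda_*$ and $B$, and a non-empty set $A\subset\R$ with at most $J$ points, such that $u\ge\delta$ on $A$ and
\begin{equation}\label{eq:decay}
u(\xi)\le C\sum_{a\in A}\langle\xi-a\rangle^{-2}\quad(\xi\in\R),\qquad
|F(\zeta)|\le C\dist(\zeta,A)^{-2}\quad(\zeta\in\C_-).
\end{equation}
\end{lemma}

\begin{proof}
The symbols $1/p$, $k/p$ and $|k|/p$ are continuous and square integrable, and their second derivatives are finite measures. Their inverse Fourier transforms therefore lie in $L^2$ and are bounded by $C\xi^{-2}$. Since $|N_1|+|N_2|\le Cu^2$, \eqref{eq:fixed} gives
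\[
u\le K*u^2,\qquad\text{where}\quad K\ge0,\quad\|K\|_2\le C,\quad K(\xi)\le C\xi^{-2}.
\]
Hence there is $C_1$ with $\|K\|_1\le C_1$ and $K*\langle\cdot\rangle^{-2}\le C_1\langle\cdot\rangle^{-2}$. Let $\delta=1/(2C_1)$. As $0<\|u\|_\infty\le C_1\|u\|_\infty^2$, we have $\|u\|_\infty\ge2\delta$.

Let $A$ be a maximal subset of $\{u\ge\delta\}$ whose points are at least $1$ apart. For $a\in A$ we have $\delta\le C\|u\|_{H^1(a-1/2,a+1/2)}$, so the number of points is bounded. Put $\rho=\sum_{a\in A}\langle\cdot-a\rangle^{-2}$. By maximality $\rho\ge1/2$ wherever $u\ge\delta$. Thus $u^2\le\delta u+C\rho$, and $u\le\delta K*u+C\rho$. Iterating this inequality $n$ times gives $u\le2C\rho+2^{-n}\|u\|_\infty$, which proves the first estimate.

For $S>0$ consider
\[
b_S(\zeta)=\prod_{a\in A}\Big(\frac{\zeta-a}{\zeta-a-iS}\Big)^2 .
\]
This function is holomorphic and bounded by $1$ in $\C_-$. On the real line $|b_S|\le S^{-2}\dist(\cdot,A)^2$, so $|Fb_S|\le CS^{-2}$ there. By the maximum principle the same bound holds in $\C_-$. For given $\zeta$ take $S=\dist(\zeta,A)$. Then $|b_S(\zeta)|\ge4^{-J}$, and the second estimate follows.
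\end{proof}

Part (ii) of the next lemma is the known fact that the excess mass vanishes \cite{LH,S,W}. Part (iii) is the conservation of flow force.

\begin{lemma}\label{lem:identities}
Every solution has the following properties, where $\Phi=\cosh F-1$.
\begin{itemize}
\item[(i)] $y<\lambda/2$.
\item[(ii)] $\int_\R y\dd\xi=-\int_\R y\Lambda y\dd\xi<0$.
\item[(iii)] For every $\xi\in\R$,
\begin{equation}\label{eq:force}
\lambda\re\int_0^\infty\Phi(\xi-iR)\dd R=\tfrac12y(\xi)^2+\cos\theta(\xi)-1 .
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
At a positive global maximum of $y$ we have $y'=0$ and $\Lambda y\ge0$. Hence $\sin\theta=0$ and $\cos\theta=1$, so $e^{-\tau}\theta'=y''\le0$. Since $\theta'=\Lambda\tau$, the first equation of \eqref{eq:main} gives $y\le\frac\lambda2(1-e^{2\tau})$ at this point. This proves (i).

Multiplying the same equation by $\cos\theta$ and by $\sin\theta$, we get
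\[
(\sin\theta)'=-\lambda\re\sinh F+y(1+\Lambda y),\qquad
\lambda\im\Phi=\big(\tfrac12y^2+\cos\theta-1\big)' .
\]
By Lemma \ref{lem:decay} and Cauchy's theorem,
\[
\int_\R\sinh F\dd\xi=0,\qquad\int_{-\infty}^\xi\Phi\dd t=i\int_0^\infty\Phi(\xi-iR)\dd R .
\]
Integration now gives the two identities. The inequality in (ii) is strict because $y=0$ implies $z'=1$, and hence $w=0$.
\end{proof}

\section{A priori estimates}\label{sec:apriori}

In this section $(w,\lambda)$ is a solitary wave. Let $d=\|y\|_\infty$. By \eqref{eq:z} we have $|z'(\xi-iR)-1|\le d/R$, and therefore
\begin{equation}\label{eq:far}
|F(\xi-iR)|\le2d/R\qquad(R\ge2d).
\end{equation}

\begin{lemma}\label{lem:amplitude}
The amplitude $d$ is bounded by an absolute constant.
\end{lemma}

\begin{proof}
Assume $d>1$. By Lemma \ref{lem:identities}(i), $-d$ is the minimum of $y$, and we may suppose that it is attained at $0$. The half-plane below $z(0)$ lies in $\Omega$, so the inward normal $-iz'(0)$ points downwards. This means that $1+\Lambda y(0)>0$. Hence
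\[
P_R*(y+d)(0)\le\frac R\pi\int_\R\frac{y(t)+d}{t^2}\dd t=-R\,\Lambda y(0)\le R .
\]
Taking $R=d/2$ and using $P_{d/2}\le4P_{2d}$, we find
\[
d^2/4\le(P_{d/2}*y(0))^2\le4P_{2d}*y^2(0).
\]
The left-hand side of \eqref{eq:force} is the real part of a bounded holomorphic function. Taking its Poisson integral and using \eqref{eq:far}, we get
\[
P_{2d}*y^2(0)\le4+2\lambda\int_{2d}^\infty|\Phi(-iR)|\dd R\le4+8d .
\]
Thus $d^2\le64+128d$.
\end{proof}

Apply Bieberbach's inequality $|a_2|\le2$ (see \cite{P}) to the univalent function $t\mapsto z\big(\xi-iR\frac{1+t}{1-t}\big)$ on the unit disc. This gives $|1+R\,\partial_RF(\xi-iR)|\le2$. In particular,
\begin{equation}\label{eq:koebe}
|F'(\xi-iR)|\le3/R,\qquad R\mapsto Re^{\tau(\xi-iR)}\ \text{ is non-decreasing}.
\end{equation}
Combining this with \eqref{eq:far} and Lemma \ref{lem:amplitude}, we obtain, with absolute constants,
\begin{equation}\label{eq:interior}
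|F(\xi-iR)|\le\begin{cases}C/R,&R\ge1,\\ C+3\log(1/R),&R\le1,\end{cases}
\qquad e^{\tau(\xi-iR)}\le C(1+1/R).
\end{equation}

The first equation of \eqref{eq:main} can be written as
\[
\theta'=\Lambda\tau=\nu-\mu,\qquad\nu=\tfrac\lambda2e^\tau,\qquad\mu=\big(\tfrac\lambda2-y\big)e^{-\tau}.
\]
Both $\nu$ and $\mu$ are positive, and $\mu\le Ce^{-\tau}$. Since $\partial_R\tau(\xi-iR)=-P_R*\Lambda\tau(\xi)$, we have
\begin{equation}\label{eq:rep}
\tau(\xi)-\tau(\xi-iR)=\int_0^RP_r*(\nu-\mu)(\xi)\dd r\le RM,\qquad M=\sup\nu .
\end{equation}

\begin{lemma}\label{lem:tau}
If $P_1*e^{-\tau}\le B$ on $\R$, then $\|\tau\|_\infty\le C$, where $C$ depends only on $B$.
\end{lemma}

\begin{proof}
By assumption $P_1*\mu\le C$, and \eqref{eq:koebe} then gives $P_1*\nu\le C$. So $\mu$ and $\nu$ have bounded integrals over intervals of unit length.

We first bound $M$. Suppose that $M\ge4$. Then the supremum is attained, say at $0$. By \eqref{eq:rep} with $R=1/M$ and the monotonicity in \eqref{eq:koebe},
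\[
\tfrac\lambda2Re^{\tau(-iR)}\ge1/e\qquad\text{for all }R\ge1/M .
\]
Apply Cauchy's theorem to $F-F(-iR)$ on the square with top side $[R,2R]$. On the other three sides, \eqref{eq:koebe} gives $|F(\zeta)-F(-iR)|\le C(1+\log(R/|\im\zeta|))$. Hence
\[
\Big|\frac1R\int_R^{2R}\tau\dd\xi-\tau(-iR)\Big|\le C .
\]
By Jensen's inequality, $\int_R^{2R}\nu\dd\xi$ is bounded below by a positive absolute constant for every $R\ge1/M$. Summing over $R=2^j/M\le1/2$, we obtain $\log M\le C$.

Now take $R=1$ in \eqref{eq:rep}. The kernel $\int_0^1P_r(t)\dd r=\frac1{2\pi}\log(1+t^{-2})$ differs from $\frac1\pi\log^+(1/|t|)$ by at most $CP_1(t)$. Using \eqref{eq:interior} and the bound on $M$, we conclude that
\begin{equation}\label{eq:Gamma}
|\tau+\Gamma|\le C,\qquad\Gamma(\xi)=\frac1\pi\int_\R\log^+\frac1{|\xi-t|}\,\mu(t)\dd t\ge0 .
\end{equation}
It remains to bound $\Gamma$. By \eqref{eq:Gamma}, $\mu\le Ce^\Gamma$, and the integral of $e^\Gamma$ over any unit interval is at most some $B_1\ge1$ depending only on $B$. Define $\beta=1/(5B_1)$ and choose $r$ with $(2r)^\beta=1/2$. We claim that
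\[
m_a:=\int_{a-r}^{a+r}\mu\dd t\le\pi(1-\beta)\qquad\text{for every }a\in\R .
\]
Otherwise $e^{\Gamma(a+t)}\ge(2t)^{\beta-1}$ for $r\le t\le1/2$, and therefore
\[
B_1\ge\int_r^{1/2}(2t)^{\beta-1}\dd t=\frac1{4\beta}=\frac54B_1,
\]
which is impossible. For $|\xi-a|\le r/2$, the points $t$ with $|t-a|>r$ make a bounded contribution to $\Gamma(\xi)$. Jensen's inequality and the claim then give
\[
e^{(1+\beta)\Gamma(\xi)}\le\frac C{m_a}\int_{a-r}^{a+r}|\xi-t|^{-(1-\beta^2)}\mu(t)\dd t .
\]
Integrating in $\xi$, we see that $e^\Gamma$, and hence $\mu$, is bounded in $L^{1+\beta}$ on unit intervals. By H\"older's inequality $\Gamma\le C$.
\end{proof}

\begin{lemma}\label{lem:speed}
There is an absolute constant $\lambda_0>0$ such that $\lambda\ge\lambda_0$.
\end{lemma}

\begin{proof}
By \eqref{eq:rep} with $R=1/M$ and by \eqref{eq:interior}, we have $M\le C\lambda(1+M)$. For small $\lambda$ it follows that $\theta'\le M\le C\lambda$.

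Let $I$ be an interval of length $R\ge2$. Cauchy's theorem on the square with top side $I$, together with \eqref{eq:interior}, gives $|\int_IF\dd\xi|\le C\log R$. We can therefore fix an absolute $R$ such that the mean of $\theta$ over every interval of length $R$ is at most $\pi/6$ in modulus. Comparing $\theta(\xi)$ with its means over $[\xi-R,\xi]$ and $[\xi,\xi+R]$, we get $|\theta|\le\pi/6+CR\lambda\le\pi/3$ for small $\lambda$.

Then $e^{-\tau}\le2\re z'$, so $P_1*e^{-\tau}\le2(1+d)$. By Lemma \ref{lem:tau}, $\|\tau\|_\infty$ is bounded by an absolute constant. Multiply the first equation of \eqref{eq:main} by $e^\tau\theta'$ and integrate by parts:
\[
\int_\R\big(e^\tau\theta'^2+e^{-\tau}\theta\sin\theta\big)\dd\xi=-\lambda\int_\R e^{2\tau}\tau'\theta\dd\xi .
\]
Since $\|\tau'\|_2=\|\theta'\|_2$, this gives $\|\theta\|_{H^1}^2\le C\lambda\|\theta\|_{H^1}^2$. For small $\lambda$ we obtain $\theta=0$, and hence $w=0$, contrary to (A).
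\end{proof}

\begin{lemma}\label{lem:energy}
If $\E\le E$, then $\|w\|_{H^2}\le C$, where $C$ depends only on $E$.
\end{lemma}

\begin{proof}
We have $L\le E$ and $V\le E$. Writing $e^{-\tau}=e^{-\tau}(1-\cos\theta)+\re z'$, we find $P_1*e^{-\tau}\le L/\pi+1+d$. So $\tau$ is bounded by Lemma \ref{lem:tau}. It follows that
\[
\|y\|_2^2\le C\int_\R y^2e^{-\tau}\dd\xi\le C(2V+d^2L),\qquad
\|y'\|_2^2=\int_\R e^{-2\tau}\sin^2\theta\dd\xi\le CL .
\]
Furthermore $|\tau|\le C|e^{-\tau}-1|\le C|z'-1|$ and $\|z'-1\|_2^2=2\|y'\|_2^2$. Thus $\tau$ is bounded in $L^2$. The system \eqref{eq:main} now bounds $w$ first in $H^1$ and then in $H^2$.
\end{proof}

\section{Concentration-compactness for \eqref{eq:main}}\label{sec:cc}

Lemma \ref{lem:decay} shows that a bounded sequence of solutions cannot vanish, and that it is concentrated near a bounded number of points. We now exclude dichotomy.

\begin{lemma}\label{lem:dichotomy}
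Let $0<\lambda_1\le\lambda_*<2$ and $B>0$. For all solutions with $\lambda_1\le\lambda\le\lambda_*$ and $\|w\|_{H^1}\le B$, the diameter of the set $A$ in Lemma \ref{lem:decay} is bounded by a constant depending only on $\lambda_1$, $\lambda_*$ and $B$. Consequently $u\le C\langle\cdot-a\rangle^{-2}$ for any $a\in A$.
\end{lemma}

\begin{proof}
Suppose that $(w_n,\lambda_n)$ are such solutions, translated so that $\min A_n=0$, and that $R_n=\max A_n\to\infty$. Passing to a subsequence, we may assume that $\lambda_n\to\lambda$ and that there are points $a_n^1,\dots,a_n^m\in A_n$ with the following properties. Their mutual distances tend to infinity, every point of $A_n$ lies within a bounded distance of one of them, and
\[
a_n^j/R_n\to b_j\in[0,1],\qquad w_n(\cdot+a_n^j)\rightharpoonup w^j=(\tau^j,y^j)\quad\text{weakly in }H^1 .
\]
Both $0$ and $1$ occur among the $b_j$. The translates of $\tau_n$, $\theta_n$ and $y_n$ converge locally uniformly. Hence $w^j$ solves \eqref{eq:main}, and it is non-zero because $u_n(a_n^j)\ge\delta$. By Lemma \ref{lem:identities}(ii),
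\[
m_j:=\int_\R y^j\dd\xi<0\qquad(j=1,\dots,m).
\]

By \eqref{eq:decay}, the integral of $|y_n|$ outside the intervals $[a_n^j-T,a_n^j+T]$ is at most $C/T$. It follows that
\[
\int_\R y_n(t)\phi(t/R_n)\dd t\to\sum_jm_j\phi(b_j)
\]
for every bounded continuous function $\phi$. Differentiating \eqref{eq:z}, we obtain for each $\zeta\in\C_-$ that
\[
R_n^2\big(z_n'(R_n\zeta)-1\big)\to f(\zeta):=-\frac1\pi\sum_j\frac{m_j}{(\zeta-b_j)^2}.
\]
As $F_n(R_n\zeta)=O(R_n^{-2})$ by \eqref{eq:decay}, we also have $R_n^2F_n(R_n\zeta)\to f(\zeta)$.

Fix $b\in(0,1)$ different from all the $b_j$. By \eqref{eq:decay},
\[
|\Phi_n(R_n(b-it))|\le CR_n^{-4}(1+t)^{-4}\qquad(t\ge0),
\]
and the right-hand side of \eqref{eq:force} at $\xi=R_nb$ is $O(R_n^{-4})$. Multiply \eqref{eq:force} at this point by $R_n^3$ and let $n\to\infty$. Since $\lambda>0$, dominated convergence gives
\begin{equation}\label{eq:balance}
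\re\int_0^\infty f(b-it)^2\dd t=0 .
\end{equation}

We evaluate this integral by residues. Write $f=f_-+f_+$, where $f_-$ contains the poles to the left of $b$ and $f_+$ those to the right. The integrals of $f_-^2$ and $f_+^2$ along the line $\re\zeta=b$ vanish. Using $f(\bar\zeta)=\overline{f(\zeta)}$, we get
\[
\re\int_0^\infty f(b-it)^2\dd t=\frac1{2i}\int_{b-i\infty}^{b+i\infty}2f_-f_+\dd\zeta
=\frac4\pi\sum_{b_j<b<b_k}\frac{m_jm_k}{(b_k-b_j)^3}.
\]
The sum is non-empty and all its terms are positive. This contradicts \eqref{eq:balance}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:compact}]
Part (i) consists of Lemmas \ref{lem:identities}(i), \ref{lem:amplitude} and \ref{lem:speed}. The estimates \eqref{eq:uniform} follow from Lemma \ref{lem:energy} and from Lemma \ref{lem:dichotomy} with $\lambda_1=\lambda_0$, once a point $a\in A$ is translated to the origin. If $w$ is even, then
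\[
\delta\le u(a)=u(-a)\le C\langle2a\rangle^{-2},
\]
so $a$ is bounded and no translation is needed.

A sequence satisfying \eqref{eq:uniform} has a subsequence that converges in $H^1$, with $\lambda_n\to\lambda\in[\lambda_0,\lambda_*]$. The limit solves \eqref{eq:main}, and it is non-zero because $\|u_n\|_\infty\ge\delta$. The maps $z_n$ converge uniformly, so the limit map is injective in $\C_-$ by Hurwitz's theorem. The limit is therefore a solitary wave or a limiting wave.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:multi}]
Such a sequence is bounded in $H^1$. By Lemma \ref{lem:dichotomy}, $|w_n|\le C\langle\cdot-a_n\rangle^{-2}$ for some points $a_n$. Along a subsequence, $|a_n^j-a_n|\to\infty$ for $j=1$ or for $j=2$. Then $w^j=0$, a contradiction.
\end{proof}

\section{Waves of small amplitude}\label{sec:small}

Small waves were constructed in \cite{IK}. Lemma \ref{lem:CWW} also requires their nondegeneracy, so we construct them again, by a frequency decomposition of the kind used in finite depth by Groves \cite{G}.

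Let $\mathcal X$ and $\mathcal Y$ be the subspaces of even functions in $H^1\times H^1$ and $L^2\times L^2$. Let $\mathcal F(w,\lambda)$ be the difference of the two sides of \eqref{eq:semilinear}. Since $H^1$ is an algebra, $\mathcal F:\mathcal X\times(0,2)\to\mathcal Y$ is real-analytic. The derivatives of $N_1$ and $N_2$ are composed of $H$ and of multiplications by functions in $H^1$, and so they are compact from $H^1$ to $L^2$. Hence $\mathcal F_w$ is Fredholm of index $0$ at every point.

\begin{lemma}\label{lem:small}
For each sign there is a continuous curve $w^\eps\in\mathcal X$, $0<\eps<\eps_0$, of solitary waves with $\lambda=2-\eps^2$. It satisfies \eqref{eq:packet} and $\|w^\eps\|_{H^1}\le C\eps^{1/2}$, and $\mathcal F_w(w^\eps,2-\eps^2)$ is invertible.
\end{lemma}

\begin{proof}
Eliminating $y=e^\tau\Lambda\tau-\frac\lambda2(e^{2\tau}-1)$ from \eqref{eq:main} gives
\begin{equation}\label{eq:scalar}
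p(\Lambda)\tau+\N(\tau)=0,\qquad p(k)=(|k|-1)^2+\eps^2|k|,
\end{equation}
where
\[
\N(\tau)=\Lambda\Big((e^\tau-1)\Lambda\tau-\tfrac\lambda2(e^{2\tau}-1-2\tau)\Big)-\re(e^F-1-F).
\]
The quadratic and cubic parts of $\N$ are
\[
\N_2=\Lambda(\tau\Lambda\tau-\lambda\tau^2)-\tfrac12\re F^2,\qquad
\N_3=\Lambda\big(\tfrac12\tau^2\Lambda\tau-\tfrac23\lambda\tau^3\big)-\tfrac16\re F^3 .
\]
Let $X^s$ be the space with norm
\[
\|\langle k\rangle^s\hat f\|_1+\eps^{1/2}\|\langle k\rangle^s\hat f\|_2 .
\]
By Young's inequality it is an algebra, with a constant independent of $\eps$. So $\N:X^2\to X^0$ is given by a power series that converges uniformly in $\eps$.

Let $\Pi$ be the projection onto the frequencies $\big||k|-1\big|<1/4$. For real even $\tau$ write $\tau_1=\Pi\tau$ and $\tau_2=\tau-\tau_1$. Then
\[
\tau_1=\eps\re\alpha,\qquad\alpha(\xi)=A(\eps\xi)e^{i\xi},
\]
where $\hat A$ is real and supported in $|k|\le1/(4\eps)$. Let $Y_j$ be the space of functions $A$ with $\hat A$ real and $\langle k\rangle^j\hat A\in L^1\cap L^2$. We take $A$ in a fixed ball of $Y_1$, so that $\tau_1=O(\eps)$ in $X^2$. All the remainders below are convergent sums of multilinear expressions in $A$, and the stated bounds hold also for their derivatives with respect to $A$.

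The operator $(1-\Pi)p(\Lambda)^{-1}$ is bounded from $X^0$ to $X^2$, uniformly in $\eps$. By the contraction principle, the $(1-\Pi)$-component of \eqref{eq:scalar} has a unique solution $\tau_2=\tau_2(A)$ in a fixed small ball of $X^2$, and
\[
\tau_2=-(1-\Pi)p(\Lambda)^{-1}\N_2(\tau_1)+O(\eps^3).
\]

To expand this, we use the following observation. Let $B$ be a product of at most three factors $A$ or $\bar A$, and let $n$ be an integer with $|n|\le3$. If $|m(k)-m(n)|\le C|k-n|$ for $|k-n|\le1$, then the multiplier with symbol $m$ acts on $B(\eps\xi)e^{in\xi}$ as multiplication by $m(n)$, up to an error $O(\eps)$ in $X^2$. This holds because $B$ is bounded in $Y_1$. The observation applies to $\Lambda$, $\Pi$ and $(1-\Pi)p(\Lambda)^{-1}$, and to $H$ when $n\ne0$. Since $p(2)=1+2\eps^2$, we obtain
\[
\N_2(\tau_1)=-\tfrac32\eps^2\re\alpha^2+O(\eps^3),\qquad
\tau_2=\tfrac32\eps^2\re\alpha^2+O(\eps^3).
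\]
The location of the spectrum of $\tau_1$ gives $\Pi\N_2(\tau_1)=0$ exactly. The coefficient of $\eps^3\re(|\alpha|^2\alpha)$ in the cross term of $\N_2(\tau_1+\tau_2)$ is $(2+1-4)\cdot\frac12\cdot\frac32=-\frac34$. In $\N_3(\tau_1)$ it is $(\frac12-\frac43)\cdot\frac34=-\frac58$. Therefore
\[
\Pi\N(\tau_1+\tau_2)=-\tfrac{11}8\eps^3\,\Pi\re(|\alpha|^2\alpha)+O(\eps^4)\qquad\text{in }X^0 .
\]

Let $D=-i\partial$, and let $\chi_\eps$ be the projection onto the frequencies $|k|<1/(4\eps)$. Since $p(1+\eps k)=\eps^2(k^2+1+\eps k)$ for these frequencies, the $\Pi$-component of \eqref{eq:scalar} is equivalent to the following equation in $Y_1$:
\[
A=T_\eps(A):=(D^2+1+\eps D)^{-1}\chi_\eps\Big(\tfrac{11}8|\chi_\eps A|^2\chi_\eps A+r_\eps(\chi_\eps A)\Big),
\]
where $r_\eps=O(\eps)$ in $Y_0$. The operators
\[
1-\chi_\eps:Y_1\to Y_0,\qquad(D^2+1+\eps D)^{-1}\chi_\eps-(D^2+1)^{-1}:Y_0\to Y_1
\]
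have norm $O(\eps)$. Hence $T_\eps=T_0+O(\eps)$ in $C^1$ on our ball, where $T_0(A)=\frac{11}8(D^2+1)^{-1}(|A|^2A)$.

The map $T_0$ has the fixed points $A_0=\mp\frac4{\sqrt{11}}\sech$, and $T_0'(A_0)$ is compact. Suppose that $B=T_0'(A_0)B$. Then $\re B$ is an even $L^2$ solution of $-v''+v-6\sech^2\cdot\,v=0$, and $\im B$ is an odd $L^2$ solution of $-v''+v-2\sech^2\cdot\,v=0$. The $L^2$ solutions of these equations are the multiples of $\sech'$ and $\sech$, respectively, which have the opposite parities. So $B=0$, and $I-T_0'(A_0)$ is invertible. For small $\eps$ it follows that $T_\eps$ has a unique fixed point $A^\eps$ in a fixed neighbourhood of $A_0$, that $A^\eps=A_0+O(\eps)$, and that $I-T_\eps'(A^\eps)$ is invertible.

This gives an even solution $w^\eps$ with $\|w^\eps\|_{H^1}\le C\eps^{1/2}$ and $y=-\tau_1+O(\eps^2)$ uniformly, which is \eqref{eq:packet}. As $\theta$ is small, $\re z'>0$ and (B) holds.

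An element of the kernel of $\mathcal F_w$ lies in every $H^m$, and its first component solves the linearization of \eqref{eq:scalar} in $X^2$. Its $(1-\Pi)$-part is determined by its $\Pi$-part, and the latter corresponds to an element of the kernel of $I-T_\eps'(A^\eps)$. Hence the kernel is trivial, and $\mathcal F_w$ is invertible.

Finally, the implicit function theorem gives a curve of solutions through each $w^\eps$. It is continuous in $H^1$, and therefore by \eqref{eq:main} in $H^3\subset X^2$. By the uniqueness of $\tau_2$ and $A^\eps$, it coincides locally with the solutions just constructed. So $w^\eps$ depends continuously on $\eps$.
\end{proof}

\section{Global continuation}\label{sec:global}

\begin{proof}[Proof of Theorem \ref{thm:global}]
We apply Lemma \ref{lem:CWW} with $\mathcal U=\mathcal X\setminus\{0\}$, with the parameter $t=2-\lambda\in(0,2)$, and with the curve of Lemma \ref{lem:small}. This gives a path $(w(s),\lambda(s))$ of even solutions with the stated regularity. It begins with the waves \eqref{eq:packet} and does not return to them for large $s$. It remains to establish the alternatives.

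Since $z'$ is continuous and non-zero, and since $z-\xi\to0$ and $z'\to1$ at infinity, condition (B) is equivalent to
\[
\inf_{a\ne b}\frac{|z(a)-z(b)|}{|a-b|}>0 .
\]
Along the path $z'=e^F$ varies continuously in $L^\infty$, so (B) holds for an open set of $s$. If (B) fails somewhere, there is therefore a first value $s_*>0$ at which it fails. By Hurwitz's theorem $z$ is still injective in $\C_-$ for $s=s_*$. Thus $w(s_*)$ is a limiting wave, and (i) holds.

Suppose now that every $w(s)$ is a solitary wave. If $N(s_n)$ is bounded, then $w(s_n)$ is bounded in $H^1$ and $\lambda(s_n)\le\lambda_*$ for some $\lambda_*<2$. The energies are then bounded, and by Theorem \ref{thm:compact}(ii) the sequence $w(s_n)$ has a convergent subsequence. This excludes the second alternative of Lemma \ref{lem:CWW}, so $N(s)\to\infty$.

If (ii) were false, there would be $s_n\to\infty$ with $\E(s_n)$ bounded and $\lambda(s_n)\le\lambda_*<2$. By Theorem \ref{thm:compact}, a subsequence of $(w(s_n),\lambda(s_n))$ would converge to a point of $\mathcal U\times[\lambda_0,\lambda_*]$. Then $N(s_n)$ would be bounded along this subsequence, which is a contradiction.
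\end{proof}

\end{document}
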